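\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
\newtheorem{prob}{Problem}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\fa}{\mathfrak a}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\Un}{\operatorname{U}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\WF}{\operatorname{WF}}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\title[On equality in the Poisson relation]{On equality in the Poisson relation for compact Lie groups and symmetric spaces}
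\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Poisson relation places the singularities of the wave trace of a closed Riemannian manifold among the lengths of its closed geodesics. Sutton proved that it is an equality for generic bi-invariant metrics on a compact Lie group, and for all bi-invariant metrics on certain groups. We determine the largest class of compact Lie groups, closed under products, on which equality holds for all bi-invariant metrics. It consists of the groups whose adjoint representation lifts to the spin group. This follows from an exact description of the singular support for every split-rank symmetric space.

Outside this class, every finite pattern of missing singularities occurs. Moreover, $\Un(4)$ and $\SO(5)\times\SO(3)\times\SU(2)$ carry isospectral bi-invariant metrics with different length spectra. We also extend generic equality to many symmetric spaces that are not split-rank, and we exhibit a symmetric space for which equality is equivalent to Lehmer's conjecture on Ramanujan's function.
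\end{abstract}

\maketitle

\section{Introduction and Proof of the Main Result}

Let $(M,g)$ be a closed connected Riemannian manifold. Its \emph{spectrum} is the list $0=E_0<E_1\leq E_2\leq\cdots$ of eigenvalues of the Laplacian. Its \emph{length spectrum} $\operatorname{Spec}_L(M,g)$ is the set of lengths of its closed geodesics, zero included. The two are linked by the \emph{wave trace} $w(t)=\sum_j e^{-it\sqrt{E_j}}$, for which Chazarain \cite{Ch} and Duistermaat and Guillemin \cite{DG} established the \emph{Poisson relation}
\[
\operatorname{SingSupp}(w)\subseteq\{\pm\tau:\tau\in\operatorname{Spec}_L(M,g)\}.
\]
We call a length \emph{silent} if $w$ is smooth near it. Since $w$ is always singular at zero, the relation is an equality precisely when no positive length is silent.

Equality holds for generic metrics \cite{DG}, and for flat manifolds and homogeneous lens spaces \cite{Ci}. In the other direction, Miatello and Rossetti found cancellations for the Laplacian on forms of flat manifolds \cite{MR}, and Koval and Vig found cancellations of many wave invariants in convex billiards \cite{KV}. The work closest to ours is that of Sutton \cite{Su}. He proved equality for generic bi-invariant metrics on every compact Lie group, and for all bi-invariant metrics on a list of groups. He also suggested that the spectrum of any bi-invariant metric should determine its length spectrum. This leaves two problems. (All Lie groups in this article are connected.)

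\begin{prob}\label{prob:which}
On which compact Lie groups is the Poisson relation an equality for every bi-invariant metric?
\end{prob}

\begin{prob}\label{prob:hear}
Do isospectral bi-invariant metrics have the same length spectrum?
\end{prob}

We answer Problem~\ref{prob:which} up to finitely many groups for each choice of semi-simple part, and with no exceptions if one asks for equality on all powers of the group (Corollary~\ref{cor:main}). We answer Problem~\ref{prob:hear} in the negative (Theorem~\ref{thm:iso}). We first recall what the leading term of the trace formula gives.

\subsection{The Trace Formula and the Morse Index}\label{sec:setup}
A compact symmetric space has the form
\begin{equation}\label{eq:type}
M=\Gamma\backslash(M_0\times\widetilde M_1\times\cdots\times\widetilde M_p).
\end{equation}
Here $M_0$ is a torus, the $\widetilde M_j$ are simply-connected and irreducible, and $\Gamma$ is a finite subgroup of the center which meets $M_0$ trivially. As in \cite{Su}, we call \eqref{eq:type} the \emph{homogeneity type} and $\widetilde M_1\times\cdots\times\widetilde M_p$ the \emph{non-Euclidean part}. A symmetric metric is given by a flat metric on $M_0$ and a scale on each $\widetilde M_j$. Each dimension contains finitely many homogeneity types \cite[Section 1.3]{Su}.

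Let $\fa$ be the tangent space of a maximal flat, identified with its dual by the metric. Let $\Lambda\subset\fa$ be the integral lattice, so that
\[
\operatorname{Spec}_L(M,g)=\{|v|:v\in\Lambda\}.
\]
Let $R^+$ be a system of positive restricted roots, with multiplicities $n_\alpha$. We normalize the roots so that the curvature operator in the direction $v\in\fa$ has the eigenvalues $\pi^2\alpha(v)^2$. Then the roots are integral on $\Lambda$. The co-roots $\alpha^\vee=2\alpha/|\alpha|^2$ lie in $\Lambda$, and they generate it when $M$ is simply-connected \cite[Section 2.4]{Su}. For $v\in\Lambda$, define the integer
\[
\nu(v)=\sum_{\alpha\in R^+}n_\alpha|\alpha(v)|,
\]
which is the same for all symmetric metrics on $M$.

\begin{lem}[{\cite[Sections 1.4 and 2.3]{Su}}]\label{lem:sutton}
Let $\tau>0$ be a length of a compact symmetric space. If $\nu$ is constant modulo $4$ on $\{v\in\Lambda:|v|=\tau\}$, then $\tau$ is not silent.
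\end{lem}

Indeed, Sutton shows that the fixed-point sets of the geodesic flow are clean. By Ziller's formula \cite{Z}, the component $\Theta$ that contains $v/|v|$ has Morse index $\nu(v)-\dim\Theta+\dim M$. The components of top dimension therefore enter the trace formula of \cite{DG} with a common phase.

We say that $M$ is \emph{split-rank} if every $n_\alpha$ is even, and we allow a Euclidean factor. A compact Lie group with a bi-invariant metric is split-rank, with $n_\alpha=2$. For split-rank spaces, \cite[Theorem 1.13]{Su} asserts equality in three cases: generic symmetric metrics, all symmetric metrics on the types in a list $\mathscr H$, and Einstein metrics.

\subsection{Which Symmetric Spaces Have Silent Lengths?}

\begin{dfn}
A split-rank space is \emph{acceptable} if $\nu(v)\equiv0\pmod 4$ for all $v\in\Lambda$.
\end{dfn}

This property is independent of the metric and passes to products. For a Lie group it says that half the sum of the positive roots is a weight of the maximal torus, which is Harish-Chandra's use of the word. Equivalently, the adjoint representation lifts to the spin group. Our main result is the following dichotomy.

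\begin{thm}\label{thm:main}
Let $(M,g)$ be a compact split-rank symmetric space.
\begin{enumerate}
\item If $M$ is acceptable, then the Poisson relation is an equality for $(M,g)$.
\item If $M$ is not acceptable, then for every non-trivial compact Lie group $V$ there are an integer $d$ and a bi-invariant metric $h$ on $V^d$ such that $(M\times V^d,g\times h)$ has a silent length.
\end{enumerate}
\end{thm}

The first statement also follows from Lemma~\ref{lem:sutton}. The substance is the converse, which requires cancellation to all orders. Let us say that a homogeneity type \emph{has property} (P) if the Poisson relation is an equality for all of its symmetric metrics.

\begin{cor}\label{cor:main}\leavevmode
\begin{enumerate}
\item A compact Lie group $U$ is acceptable if and only if all of its powers $U^d$ have property {\rm(P)}. Hence the acceptable groups form the largest class of compact Lie groups that is closed under products and whose members have property {\rm(P)}.
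\item A split-rank type $M$ is acceptable if and only if $M\times T$ has property {\rm(P)} for every torus $T$.
\item Fix a split-rank non-Euclidean part. For all but finitely many types with that non-Euclidean part, property {\rm(P)} is equivalent to acceptability.
\end{enumerate}
\end{cor}

Exceptions do occur in (3). For instance, $\SO(3)$ has property (P) and is not acceptable.

\begin{rem}
The conditions on the reducible members of $\mathscr H$ are imposed on each factor separately, while acceptability concerns the sum over the factors. For example, $\Gamma\backslash\SU(2)^d$ is acceptable exactly when each element of $\Gamma\leq\{\pm1\}^d$ has an even number of entries $-1$. This includes $\SO(4)$, whereas for $d\geq2$ the list $\mathscr H$ allows only trivial $\Gamma$.

Theorem~\ref{thm:main} also shows that two entries of that list, as stated in the arXiv version of \cite{Su}, must be narrowed. For a factor $\SU(2k)$, the projection of $\Gamma$ must have even index in the center, and being a proper subgroup is not enough. Indeed, the vector $\frac12(1,1,1,-1,-1,-1)$ in the lattice of $\SU(6)/\{\pm I\}$ has $\nu=18$. For a factor $S^{4k+3}$, the projection must be trivial.
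\end{rem}

The next two theorems show how badly equality can fail among Lie groups.

\begin{thm}\label{thm:pattern}\leavevmode
\begin{enumerate}
\item The metrics with a silent length are dense among the bi-invariant metrics on $\SO(3)\times\SU(2)$.
\item Let $L\geq1$ be an integer and let $S\subseteq\{1,\ldots,L\}$. There is a compact Lie group with a bi-invariant metric whose length spectrum is $\{\sqrt N:N\in\Z_{\geq0}\}$ and whose wave trace has singular support $\{\sqrt N:N\in S\}$ in the interval $(0,\sqrt L\,]$.
\end{enumerate}
\end{thm}

By (1), the residual set of metrics in \cite{Su} can have empty interior. By (2), the first positive singularity can lie arbitrarily far beyond the length of the shortest closed geodesic.

\begin{thm}\label{thm:iso}
The groups $\Un(4)$ and $\SO(5)\times\SO(3)\times\SU(2)$ carry isospectral bi-invariant metrics whose length spectra are $\{\sqrt{2N}:N\in\Z_{\geq0}\}$ and $\{\sqrt N:N\in\Z_{\geq0}\}$, respectively. The product of these two groups carries two isospectral bi-invariant metrics with different length spectra.
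\end{thm}

Finally, we consider the split-rank hypothesis. It can be weakened considerably in the generic statement.

\begin{thm}\label{thm:generic}
Suppose that each factor $\widetilde M_j$ in \eqref{eq:type} satisfies one of the following conditions.
\begin{enumerate}
\item It is split-rank or has rank one.
\item The group $\Gamma$ projects trivially to its center, and it is a complex or quaternionic Grassmannian, $\SO(2n)/\Un(n)$, a complex quadric of even complex dimension, or one of the two exceptional Hermitian symmetric spaces.
\end{enumerate}
Then the Poisson relation is an equality for all symmetric metrics on $M$ outside a countable union of hyperplanes. If $M$ is irreducible, it is an equality for every symmetric metric.
\end{thm}

On the other hand, the hypothesis cannot be dropped from Sutton's statements about trivial $\Gamma$ and about Einstein metrics. Write $S^n_\ell$ for the round sphere whose great circles have length $\ell$. On a product of spheres, let $\iota$ be the map that is antipodal on every factor.

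\begin{thm}\label{thm:spheres}\leavevmode
\begin{enumerate}
\item The spaces $S^1_{\sqrt3}\times S^2_1$ and $S^2_2\times S^2_1$ have silent lengths.
\item The Einstein symmetric space $(S^2_1)^5/\iota$ has a silent length.
\item Let $\ell^2$ be irrational. The Poisson relation is an equality for the symmetric space $(S^1_\ell\times(S^2_1)^8)/\iota$ if and only if Ramanujan's tau function never vanishes.
\end{enumerate}
\end{thm}

\subsection{Proof of Theorem~\ref{thm:main}}
The argument rests on a proposition and a lemma, which are proved in Section~\ref{sec:compute}. Let $M$ be split-rank, and put $k_\alpha=n_\alpha/2$, $K=\sum_{\alpha\in R^+}k_\alpha$ and $\rho=\frac12\sum_{\alpha\in R^+}k_\alpha\alpha$. Then
\[
\chi(v)=e^{2\pi i\langle\rho,v\rangle}=(-1)^{\nu(v)/2}
\]
is a character of $\Lambda$, which is trivial exactly when $M$ is acceptable. Let $\E$ denote the expectation over a standard Gaussian vector $\xi\in\fa$. For $v\in\fa$ and $s>0$, set
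\begin{gather*}
Q(x)=\prod_{\alpha\in R^+}\prod_{j=0}^{k_\alpha-1}\bigl(\langle x,\alpha^\vee\rangle^2+4\pi^2j^2\bigr),\qquad
H(v,s)=\frac{\E\,Q(2sv+\sqrt{2s}\,\xi)}{\E\,Q(\sqrt{2s}\,\xi)},\\
C_N(s)=\sum_{v\in\Lambda,\ |v|^2=N}\chi(v)H(v,s).
\end{gather*}

\begin{prop}\label{prop:criterion}
Let $N>0$ be real. The wave trace of a compact split-rank symmetric space is smooth near $\sqrt N$ if and only if $C_N(s)=0$ for all $s>0$.
\end{prop}

We record three properties of $H$.
\begin{enumerate}
\item[(H1)] We have $H>0$ and $H(0,s)=1$. For fixed $s$, the function $H(\cdot,s)$ is a polynomial of degree at most $2K$.
\item[(H2)] On a Riemannian product, $H$ and $\chi$ are the products of the corresponding functions of the factors.
\item[(H3)] On a Lie group, $H(v,s)$ is a polynomial in $s$. Multiplying the metric by $a>0$ replaces it with $H(v,as)$.
\end{enumerate}
The first two are clear from the definition. For the third, note that on a Lie group $Q$ is a constant multiple of $\Pi^2$, where $\Pi=\prod_{\alpha\in R^+}\alpha$. By homogeneity,
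\begin{equation}\label{eq:Hgroup}
H(v,s)=\frac{\E\,\Pi(\xi+\sqrt{2s}\,v)^2}{\E\,\Pi(\xi)^2}.
\end{equation}
Odd powers of $\sqrt s$ have coefficients that are odd in $\xi$, so they drop out. Rescaling the metric replaces $\xi$ with $\xi/\sqrt a$, and this gives (H3).

The lemma says that a non-trivial character can be balanced by positive weights that depend only on length.

\begin{lem}\label{lem:balance}
Let $\Lambda$ be a lattice in a Euclidean space, let $\chi:\Lambda\to\{\pm1\}$ be a non-trivial character, and let $D\geq0$. There are $l\geq1$ distinct numbers $N_1,\ldots,N_l\in\{|v|^2:v\in\Lambda\}$ and positive integers $m_1,\ldots,m_l$ such that
\[
\sum_{i=1}^l m_i\sum_{v\in\Lambda,\ |v|^2=N_i}\chi(v)f(v)=0
\]
for every polynomial $f$ of degree at most $D$.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $\chi$ is trivial and $\sqrt N$ is a length, then $C_N>0$ by (H1). This proves (1).

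Now suppose that $\chi$ is non-trivial. Give $V$ a bi-invariant metric $h_0$ whose smallest positive squared length is $1$, and let $b>1$ be the next one. Let $c(s)$ be the function $C_1(s)$ of $(V,h_0)$. By (H3), it is a polynomial, say of degree at most $e$. Apply Lemma~\ref{lem:balance} to the lattice of $M$ with $D=2K+2e$. Choose a number $N$ which is not a squared length of $M$ and is so large that
\begin{equation}\label{eq:large}
\min(2,b)\,(N-N_i)>N\qquad(i=1,\ldots,l).
\end{equation}
Let $d=\sum m_i$. Let $h$ be the product metric on $V^d$ in which, for each $i$, exactly $m_i$ factors carry the metric $(N-N_i)h_0$.

Consider a lattice vector of $M\times V^d$ with squared length $N$. By the choice of $N$, it has a non-zero component in some copy of $V$. By \eqref{eq:large}, it has only one such component, and that component is a shortest vector. If this copy has the metric $(N-N_i)h_0$, then the component in $M$ has squared length $N_i$. Conversely, every vector of this form has squared length $N$. So $\sqrt N$ is a length. By (H2) and (H3), the function $C_N$ of the product is
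\[
\sum_{i=1}^l m_i\sum_{v\in\Lambda,\ |v|^2=N_i}\chi(v)\,H(v,s)\,c\bigl((N-|v|^2)s\bigr).
\]
For each $s$, the expression that multiplies $\chi(v)$ is a polynomial in $v$ of degree at most $D$. The sum therefore vanishes, and $\sqrt N$ is silent by Proposition~\ref{prop:criterion}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Statements (1) and (2) follow by taking $V=U$ and $V=S^1$.

For (3), let $z$ be the order of the center of the non-Euclidean part. Then $|\Gamma|\leq z$. Every element of finite order in $M_0$ lies in a subtorus of dimension at most one. So the projection of $\Gamma$ to $M_0$ lies in a subtorus of dimension at most $z$, and this subtorus has a complement. Thus the type of $M$ is $M'\times T^k$, where $M'$ belongs to a finite list.

If $M$ is not acceptable, then neither is $M'$. Hence $M'\times T^d$ has a metric with a silent length $\sqrt N$, for some $d=d(M')$. Taking the product with circles longer than $\sqrt N$ does not change $C_N$. So $M$ fails to have property (P) whenever $k\geq d(M')$.
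\end{proof}

\subsection{Concluding Remarks}
Proposition~\ref{prop:criterion} decides whether a given length of a split-rank space is silent by finitely many polynomial conditions. We have not, however, listed the exceptional types in Corollary~\ref{cor:main}(3). We also do not know whether equality holds for the irreducible spaces not covered by Theorem~\ref{thm:generic}, such as $\SU(3)/\SO(3)$. Theorem~\ref{thm:spheres}(3) shows that deciding equality for all symmetric metrics would settle Lehmer's conjecture \cite{Le}.

\medskip
\noindent\textbf{Structure of the Paper.}
Section~\ref{sec:compute} contains the proofs of Proposition~\ref{prop:criterion} and Lemma~\ref{lem:balance}. In Section~\ref{sec:classical} we specialize to the classical groups and prove Theorems~\ref{thm:pattern} and~\ref{thm:iso}. Theorems~\ref{thm:generic} and~\ref{thm:spheres} are proved in Section~\ref{sec:beyond}.

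\section{Computing the Singular Support in a Split-Rank Space}\label{sec:compute}

It is classical to apply Poisson summation to the heat equation of a compact Lie group; see, for instance, \cite{F}. In this section we use it to describe the singular support of the wave trace exactly.

\subsection{Spherical Means}
Let $F(x)=\sum_\lambda a(\lambda)e^{2\pi i\langle\lambda,x\rangle}$, where $\lambda$ runs over a lattice in $\R^r$ and the coefficients are real and of polynomial growth. We say that $F$ \emph{represents the spectrum} of $(M,g)$ if there are constants $\kappa>0$ and $c\geq0$ such that
\begin{equation}\label{eq:represent}
\sum_\lambda a(\lambda)e^{-4\pi^2t|\lambda|^2}=\kappa\sum_je^{-t(E_j+c)}\qquad(t>0).
\end{equation}
For a distribution $G$ on $\R^r$, define the distribution $G^\flat$ on $(0,\infty)$ by $\langle G^\flat,\varphi\rangle=\langle G,\varphi(|x|)\rangle$.

\begin{lem}\label{lem:means}\leavevmode
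\begin{enumerate}
\item If $F$ represents the spectrum of $(M,g)$, then $F^\flat$ is real and has the same singular support in $(0,\infty)$ as the wave trace.
\item If $G$ is supported on a finite subset of the sphere $|x|=\tau>0$, then $G^\flat$ is supported at $\tau$. It vanishes if and only if $\langle G,e^{s|x|^2}\rangle=0$ for all $s>0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Put $\sigma_j=\sqrt{E_j+c}$ and $w_c(t)=\sum_je^{-it\sigma_j}$. By \eqref{eq:represent}, the sum of $a(\lambda)$ over the sphere $2\pi|\lambda|=\sigma$ equals $\kappa\,\#\{j:\sigma_j=\sigma\}$. For $\sigma=2\pi|\lambda|>0$, the integral of $e^{2\pi i\langle\lambda,x\rangle}$ over $|x|=t$ is
\[
(2\pi)^{r/2}t^{r-1}(t\sigma)^{1-r/2}J_{r/2-1}(t\sigma)=\operatorname{Re}\bigl(t^{r-1}\beta(t\sigma)e^{-it\sigma}\bigr),
\]
where $\beta(y)=(2\pi)^{r/2}y^{1-r/2}e^{iy}H^{(2)}_{r/2-1}(y)$. By the asymptotic expansion of the Hankel function, $\beta$ is an elliptic classical symbol of order $(1-r)/2$ as $y\to+\infty$.

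It follows that, modulo smooth functions on $(0,\infty)$,
\[
w=A(t,i\partial_t)w_c\quad\text{and}\quad F^\flat=\kappa\operatorname{Re}\bigl(B(t,i\partial_t)w_c\bigr),
\]
where the symbols are given for large positive $\sigma$ by
\[
A(t,\sigma)=e^{it(\sigma-\sqrt{\sigma^2-c})},\qquad B(t,\sigma)=t^{r-1}\beta(t\sigma).
\]
The wave front set of the tempered distribution $w_c$ lies in the half-line of directions $\sigma>0$, where both operators are elliptic. So both preserve this wave front set. Complex conjugation reverses the half-line, so taking the real part does not change the singular support.

(2) The distribution $G^\flat$ is a finite combination of derivatives of $\delta_\tau$. It is therefore zero exactly when it annihilates all of the functions $e^{st^2}$ with $s>0$.
\end{proof}

\subsection{The Exact Criterion}
Let $M$ be split-rank, let $\Lambda^*$ be the dual lattice, and set
\[
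P(\lambda)=\prod_{\alpha\in R^+}\prod_{j=0}^{k_\alpha-1}\bigl(\langle\lambda,\alpha^\vee\rangle^2-j^2\bigr).
\]
We use the following facts; see \cite[Chapter II]{T} and \cite[Section 2]{BOP}. The root system is reduced, and $\langle\rho,\alpha^\vee\rangle=k_\alpha$ for each simple root $\alpha$. The space $L^2(M)$ is the multiplicity-free sum of the spherical representations, which are indexed by the dominant $\mu\in\Lambda^*$. The summand with index $\mu$ has dimension $P(\mu+\rho)/P(\rho)$, and the Laplacian acts on it by $4\pi^2(|\mu+\rho|^2-|\rho|^2)$.

\begin{proof}[Proof of Proposition~\ref{prop:criterion}]
The polynomial $P$ is invariant under the Weyl group. So is the set $\rho+\Lambda^*$, because a simple reflection sends $\rho$ to $\rho-k_\alpha\alpha$. Suppose that $\lambda\in\rho+\Lambda^*$ is dominant and $P(\lambda)\neq0$. For each simple root, the non-negative integer $\langle\lambda,\alpha^\vee\rangle$ is then at least $k_\alpha$. Hence $\lambda$ is regular and $\lambda-\rho$ is dominant.

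The points of $\rho+\Lambda^*$ at which $P\neq0$ thus form free Weyl orbits, one for each spherical representation. Consequently,
\begin{equation}\label{eq:F}
F(x)=\sum_{\lambda\in\rho+\Lambda^*}P(\lambda)e^{2\pi i\langle\lambda,x\rangle}
\end{equation}
represents the spectrum of $M$. Since $P(\partial/2\pi i)=(-4\pi^2)^{-K}Q(\partial)$, Poisson summation gives
\[
F=(-4\pi^2)^{-K}\operatorname{vol}(\fa/\Lambda)\sum_{v\in\Lambda}\chi(v)\,Q(\partial)\delta_v.
\]
Near $\sqrt N$, the distribution $F^\flat$ is therefore a non-zero multiple of $G^\flat$, where $G=\sum_{|v|^2=N}\chi(v)Q(\partial)\delta_v$. Now $Q$ is even, and
\[
e^{s|v+x|^2}=e^{s|v|^2}\,\E\,e^{\langle x,\,2sv+\sqrt{2s}\,\xi\rangle}.
\]
Applying $Q(\partial_x)$ at $x=0$, we obtain
\[
\langle G,e^{s|x|^2}\rangle=e^{sN}\,\E\,Q(\sqrt{2s}\,\xi)\cdot C_N(s).
\]
A distribution supported at a point is smooth only if it is zero. So the proposition follows from Lemma~\ref{lem:means}.
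\end{proof}

\subsection{Balancing a Character}

\begin{proof}[Proof of Lemma~\ref{lem:balance}]
Let $\mathcal P$ be the space of real polynomials of degree at most $D$. For each $N\in\{|v|^2:v\in\Lambda\}$, define $\omega_N\in\mathcal P^*$ by
\[
\omega_N(f)=\sum_{v\in\Lambda,\ |v|^2=N}\chi(v)f(v).
\]
We claim that $0$ lies in the convex hull of the $\omega_N$. Suppose not. Their span is finite-dimensional, so some non-zero linear functional on it is non-negative on all of them. In other words, there is $f\in\mathcal P$ for which the numbers $\omega_N(f)$ are non-negative and not all zero. Then
\[
I(\varepsilon)=\sum_N\omega_N(f)e^{-\varepsilon N}=\sum_{v\in\Lambda}\chi(v)f(v)e^{-\varepsilon|v|^2}
\]
satisfies $I(\varepsilon)\geq I(1)>0$ for $0<\varepsilon\leq1$.

On the other hand, write $\chi(v)=e^{2\pi i\langle\rho,v\rangle}$, where $\rho\notin\Lambda^*$. If $r$ is the rank of $\Lambda$, then Poisson summation gives
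\[
|I(\varepsilon)|\leq\mathrm{const}\cdot\varepsilon^{-D-r/2}\sum_{\lambda\in\rho+\Lambda^*}(1+|\lambda|)^De^{-\pi^2|\lambda|^2/\varepsilon}\qquad(0<\varepsilon\leq1).
\]
Since $0\notin\rho+\Lambda^*$, the right side tends to zero with $\varepsilon$. This contradiction proves the claim.

So some finite convex combination of the $\omega_N$ vanishes. Each $\omega_N$ takes integer values on the monomials in the coordinates given by a basis of $\Lambda$. The coefficients of the combination can therefore be chosen rational. Discard those that are zero and clear denominators.
\end{proof}

\section{Silent Lengths in the Classical Groups}\label{sec:classical}

On each of $\Un(n)$, $\SO(2n)$, $\SO(2n+1)$ and $\Sp(n)$, let $g_0$ be the bi-invariant metric for which the usual basis $e_1,\ldots,e_n$ of the integral lattice is orthonormal. We call $g_0$ the \emph{standard metric}. We have $\rho+\Lambda^*=(\Z+\frac12)^n$ for $\SO(2n+1)$, and for $\Un(n)$ with $n$ even. In these cases $\chi(v)=(-1)^{v_1+\cdots+v_n}$. In all other cases $\rho+\Lambda^*=\Z^n$ and $\chi$ is trivial. Recall that $\SU(2)=\Sp(1)$.

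\subsection{The Shortest Geodesics}

\begin{lem}\label{lem:first}
For every $f\in\Q[s]$ there are a positive integer $m$ and a product of classical groups with standard metrics for which $C_1=mf$.
\end{lem}

\begin{proof}
Let $\psi_0,\psi_1,\ldots$ be the orthonormal Hermite polynomials for the standard Gaussian measure on $\R$. By the Vandermonde identity, $\Pi(x)$ is a constant multiple of $\det(\psi_j(x_i))_{1\leq i\leq n,\ j\in J}$, where
\[
J=\begin{cases}
\{0,1,\ldots,n-1\}&\text{for }\Un(n),\\
\{0,2,\ldots,2n-2\}&\text{for }\SO(2n),\\
\{1,3,\ldots,2n-1\}&\text{for }\SO(2n+1)\text{ and }\Sp(n).
\end{cases}
\]
Expand the determinant along its $i$-th row. The minors are orthogonal and have equal norms in the Gaussian $L^2$-space of the remaining variables. So \eqref{eq:Hgroup} gives
\[
H(\pm e_i,s)=\frac1n\sum_{j\in J}h_j(s),\qquad h_j(s)=\E\,\psi_j(\xi_1+\sqrt{2s})^2.
\]
Here $h_j\in\Q[s]$ has degree exactly $j$.

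Put $A_n=2(h_0+h_2+\cdots+h_{2n-2})$ and $B_n=2(h_1+h_3+\cdots+h_{2n-1})$. The polynomials $C_1$ of $\SO(2n)$, $\Sp(n)$, $\SO(2n+1)$ and $\Un(2n)$ are then
\[
A_n,\qquad B_n,\qquad -B_n,\qquad -A_n-B_n,
\]
respectively. Since $C_1$ is additive under products of these groups, every integral combination of the $A_n$ and $B_n$ occurs. These polynomials form a basis of $\Q[s]$, and the lemma follows.
\end{proof}

\subsection{Prescribing the Singularities}

\begin{proof}[Proof of Theorem~\ref{thm:pattern}]
(1) Let $a$ and $b$ be coprime positive integers with $b$ odd. Give $\SO(3)\times\SU(2)$ the metric $a^2g_0\times b^2g_0$. The lattice vectors of length $ab$ are the integer solutions of $a^2x^2+b^2y^2=a^2b^2$, namely $(\pm b,0)$ and $(0,\pm a)$. By \eqref{eq:Hgroup}, we have $H=1+2a^2b^2s$ at all four. The character $\chi$ equals $-1$ at the first two and $1$ at the last two. So $ab$ is silent. The positive multiples of these metrics are dense.

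(2) Let $\mathscr C$ be the class of products of classical groups in which each factor carries a positive integer multiple of its standard metric. For $X\in\mathscr C$, all squared lengths are integers. By \eqref{eq:Hgroup}, (H2) and (H3), the series
\[
\Phi_X(s,q)=\sum_{N\geq0}C_N(s)q^N
\]
lies in $1+q\,\Q[s][[q]]$ and is multiplicative in $X$. Multiplying the metric by $N$ replaces it with $\Phi_X(Ns,q^N)$.

We claim that every $X\in\mathscr C$ has a partner $X'\in\mathscr C$ with $\Phi_{X\times X'}\equiv1\pmod{q^{L+1}}$. Suppose that $Y\in\mathscr C$ has $X$ as a factor and that
\[
\Phi_Y\equiv1+f(s)q^N\pmod{q^{N+1}}.
\]
This holds for $Y=X$ and $N=1$. By Lemma~\ref{lem:first}, there are $m\geq1$ and a product $(Z,g_0)$ of classical groups with $C_1(s)=-mf(s/N)$. Then the series of $Y^m\times(Z,Ng_0)$ is congruent to $1$ modulo $q^{N+1}$. The claim follows by induction on $N$.

The series $\Phi_X$ with $X\in\mathscr C$, taken modulo $q^{L+1}$, therefore form a group. The circle of length $\sqrt N$ has the series $1+2q^N+2q^{4N}+\cdots$. By adjusting one coefficient at a time, we see that the circles generate the image of the multiplicative group $1+2q\Z[[q]]$. So there is $X\in\mathscr C$ with
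\[
\Phi_X\equiv1+2\sum_{N\in S}q^N\pmod{q^{L+1}}.
\]
Multiply $X$ by the torus $\R^4/\Z^4$ and by a partner of this torus. The congruence is unchanged, and by Lagrange's theorem every non-negative integer is now a squared length. Proposition~\ref{prop:criterion} completes the proof.
\end{proof}

\subsection{An Isospectral Pair}
We use the classical splitting of a moment determinant into its even and odd parts. Factorizations of this kind, which relate unitary groups to orthogonal and symplectic ones, were applied to dimension data and isospectrality by An, Yu and Yu \cite{AYY} and by Yu \cite{Y}.

\begin{proof}[Proof of Theorem~\ref{thm:iso}]
Give $\Un(4)$ and $\SO(5)$ the metric $2g_0$, and give $\SO(3)$ and $\SU(2)$ the metric $g_0$. Put $z=e^{-2\pi^2t}$ and $\theta_j=\sum_{x\in\Z+1/2}x^jz^{x^2}$, so that $\theta_j=0$ for odd $j$. We compute the heat traces from \eqref{eq:represent} and \eqref{eq:F}, up to factors of the form $Ae^{Bt}$ with $A>0$.

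For $\Un(4)$, expanding the square of the Vandermonde determinant gives
\begin{align*}
\sum_{x\in(\Z+1/2)^4}\ \prod_{i<j}(x_i-x_j)^2\,z^{|x|^2}&=24\det(\theta_{i+j})_{0\leq i,j\leq3}\\
&=24(\theta_0\theta_4-\theta_2^2)(\theta_2\theta_6-\theta_4^2).
\end{align*}
For $\SO(5)$, we get
\[
\sum_{x,y\in\Z+1/2}x^2y^2(x^2-y^2)^2z^{x^2+y^2}=2(\theta_2\theta_6-\theta_4^2).
\]
For $\SO(3)\times\SU(2)$, we get the sum of $u^2v^2z^{2(u^2+v^2)}$ over $u\in\Z+\frac12$ and $v\in\Z$. Set $x=u+v$ and $y=u-v$. Then $(x,y)$ runs over the points of $(\Z+\frac12)^2$ with $x+y$ odd. The map $y\mapsto-y$ exchanges this set with its complement in $(\Z+\frac12)^2$. So the sum equals
\[
\frac1{32}\sum_{x,y\in\Z+1/2}(x^2-y^2)^2z^{x^2+y^2}=\frac1{16}(\theta_0\theta_4-\theta_2^2).
\]
The heat traces of $\Un(4)$ and of $\SO(5)\times\SO(3)\times\SU(2)$ thus differ by a factor $Ae^{Bt}$. Both tend to $1$ as $t\to\infty$, so they are equal.

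The squared lengths of the two spaces are the values on $\Z^4$ of
\[
2(v_1^2+v_2^2+v_3^2+v_4^2)\quad\text{and}\quad 2v_1^2+2v_2^2+v_3^2+v_4^2.
\]
By Lagrange's theorem, the first form takes all even non-negative values. The second takes all non-negative integer values. Indeed, among four integers there are two, say $a$ and $b$, of the same parity, and $a^2+b^2=2(\frac{a+b}2)^2+2(\frac{a-b}2)^2$.

Finally, call these two metrics $g_1$ and $g_2$. On the product group, $g_1\times3g_2$ and $3g_1\times g_2$ are isospectral. Their shortest non-trivial closed geodesics have lengths $\sqrt2$ and $1$.
\end{proof}

\section{Symmetric Spaces That Are Not Split-Rank}\label{sec:beyond}

\subsection{Generic Equality}
We follow the method of \cite{Su}, which is to control $\nu$ modulo $4$ by the lengths of the components of a lattice vector.

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
For $v\in\Lambda$, the number $\nu(v)$ is a sum of contributions from the factors $\widetilde M_j$. We claim that each contribution is determined modulo $4$ by the length of the corresponding component $u$ of $v$.

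On a factor of rank one, $|u|$ determines $u$ up to sign. On a split-rank factor,
\[
\nu(u)=2\sum k_\alpha|\alpha(u)|\equiv2\sum k_\alpha\alpha(u)^2\pmod4.
\]
The last sum is a Weyl-invariant quadratic form on an irreducible factor, so it is a fixed multiple of $|u|^2$.

A factor as in (2) has a root system of type $C_r$ or $BC_r$, and $u$ lies in its co-root lattice $\Z^r$. Let $a$, $b$ and $c$ be the multiplicities of $e_i\pm e_j$, $e_i$ and $2e_i$. For all of the listed spaces, $a$ and $b$ are even \cite[Chapter X, Table VI]{He}. Since $|u_i+u_j|+|u_i-u_j|$ is even, we obtain
\[
\nu(u)\equiv(b+2c)\sum|u_i|\equiv(b+2c)\sum u_i^2\pmod4.
\]
This proves the claim.

Suppose that the components of $v,v'\in\Lambda$ in some $\widetilde M_j$ have different lengths. Then $g(v,v)=g(v',v')$ is a non-trivial linear condition on the symmetric metric $g$. Outside these countably many hyperplanes, Lemma~\ref{lem:sutton} applies to every positive length. If $M$ is irreducible, no metric satisfies such a condition.
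\end{proof}

\subsection{Products of Two-Spheres}
Let $X=S^1_{\ell_0}\times S^2_{\ell_1}\times\cdots\times S^2_{\ell_m}$. The circle may be absent, in which case the index $0$ is omitted throughout. The integral lattice consists of the vectors $(\ell_jk_j)$ with $k_j\in\Z$.

\begin{lem}\label{lem:twospheres}
Let $\tau>0$, and suppose that every integer solution of $\sum_{j=0}^m\ell_j^2k_j^2=\tau^2$ has $k_1\cdots k_m\neq0$. Then the wave trace of $X$ is smooth near $\tau$ if and only if
\[
\sum(-1)^{k_1+\cdots+k_m}|k_1\cdots k_m|=0,
\]
where the sum is over these solutions.
\end{lem}

\begin{proof}
Consider the following distributions on $\R$:
\begin{gather*}
\delta_\Z=\sum_{k\in\Z}\delta_k,\qquad f(x)=\sum_{\lambda\in\Z+1/2}|\lambda|e^{2\pi i\lambda x},\\
f_0(x)=\sum_{\lambda\in\Z+1/2}\lambda e^{2\pi i\lambda x}=\frac1{2\pi i}\sum_{k\in\Z}(-1)^k\delta_k'.
\end{gather*}
The sphere $S^2_\ell$ has the eigenvalues $4\pi^2(\lambda^2-\frac14)/\ell^2$ with multiplicity $2\lambda$, for $\lambda=\frac12,\frac32,\ldots$. So
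\[
F(x)=\delta_\Z(x_0/\ell_0)\prod_{j=1}^mf(x_j/\ell_j)
\]
represents the spectrum of $X$. The distribution $f-f_0$ has only negative frequencies, and $f+f_0$ has only positive frequencies. In particular, $f$ is smooth away from $\Z$.

We use two standard facts \cite[Section 8.2]{Ho}. First, for any distribution $G$, we have $(\tau,1)\in\WF(G^\flat)$ only if $(x,x)\in\WF(G)$ for some $x$ with $|x|=\tau$. Second, if $(x,\eta)$ lies in the wave front set of a tensor product and $\eta_j\neq0$, then $(x_j,\eta_j)$ lies in the wave front set of the $j$-th factor.

By the second fact, $(x,x)\in\WF(F)$ forces $x$ to be a lattice vector. Let $x=(\ell_jk_j)$ be a lattice vector of length $\tau$. In the $j$-th factor of $F$, write
\[
f=\sgn(k_j)f_0+\bigl(f-\sgn(k_j)f_0\bigr).
\]
The frequencies of the second summand have the sign opposite to that of $x_j\neq0$. So no term involving this summand has $(x,x)$ in its wave front set. It follows that $(\tau,1)\notin\WF(F^\flat-G^\flat)$, where $G$ is a non-zero constant multiple of
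\[
\sum\ \prod_{j=1}^m(-1)^{k_j}\sgn(k_j)\cdot\partial_1\cdots\partial_m\delta_{(\ell_0k_0,\ldots,\ell_mk_m)},
\]
summed over the solutions.

The distribution $F^\flat$ is real, so it is singular at $\tau$ exactly when $(\tau,1)\in\WF(F^\flat)$. Since $G^\flat$ is supported at $\tau$, this happens exactly when $G^\flat\neq0$. Finally, $\langle G,e^{s|x|^2}\rangle$ is a non-zero constant times $s^me^{s\tau^2}$ times the sum in the statement. Now apply Lemma~\ref{lem:means}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spheres}]
(1) The solutions of $3k_0^2+k_1^2=4$ are $(0,\pm2)$ and $(\pm1,\pm1)$. They contribute $4$ and $-4$ to the sum in Lemma~\ref{lem:twospheres}. The solutions of $4k_1^2+k_2^2=20$ are $(\pm2,\pm2)$ and $(\pm1,\pm4)$, and they contribute $16$ and $-16$. So the lengths $2$ and $\sqrt{20}$ are silent in the respective spaces.

For (2) and (3), let $\ell_1=\cdots=\ell_m=1$. The integral lattice of $X/\iota$ consists of that of $X$ together with the vectors $(\ell_ju_j/2)$ in which all $u_j$ are odd. The antipodal map acts by $(-1)^k$ on spherical harmonics of degree $k$. So $F+F^*$ represents the spectrum of $X/\iota$, where
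\begin{gather*}
F^*(x)=\delta_\Z\bigl(x_0/\ell_0+\tfrac12\bigr)\prod_{j=1}^mf^*(x_j),\\
f^*(x)=\sum_{\lambda\in\Z+1/2}(-1)^{|\lambda|-1/2}|\lambda|e^{2\pi i\lambda x}.
\end{gather*}
Since $(-1)^{|\lambda|-1/2}|\lambda|=-i\lambda e^{\pi i\lambda}$, we have
\[
f^*(x)=-if_0\bigl(x+\tfrac12\bigr)=\frac1{2\pi}\sum_{u\text{ odd}}(-1)^{(u-1)/2}\delta'_{u/2}.
\]

Let $\tau$ be a length of $X/\iota$ that is not a length of $X$. Then $F^\flat$ is smooth near $\tau$. By Lemma~\ref{lem:means}, $\tau$ is silent exactly when
\[
\sum\ \prod_{j=1}^m(-1)^{(u_j-1)/2}u_j=0,
\]
where the sum is over the odd solutions of $\sum_{j=0}^m\ell_j^2u_j^2=4\tau^2$. Define $p_e(n)$ by $\prod_{k\geq1}(1-q^k)^e=\sum_np_e(n)q^n$. Jacobi's identity states that
\[
\sum_{u\text{ odd}}(-1)^{(u-1)/2}u\,q^{(u^2-1)/8}=2\prod_{k\geq1}(1-q^k)^3.
\]
So the sum of the products above over the odd solutions of $u_1^2+\cdots+u_m^2=8n+m$ is $2^mp_{3m}(n)$. For $m\geq3$, such solutions exist for every $n\geq0$, since $n$ is a sum of three triangular numbers.

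(2) Take $m=5$ and no circle. Newman found that $p_{15}(53)=0$ \cite{N} (see also \cite{Se}). Hence the length $\frac12\sqrt{429}$, whose square is not an integer, is silent.

(3) Take $m=8$ and $\ell_0=\ell$. As $\ell^2$ is irrational, the length of a lattice vector determines the lengths of its components in the circle and in $(S^2_1)^8$. So a length of $X$ is attained only by lattice vectors of $X$. On these vectors,
\[
\nu=2\sum_{j\geq1}|k_j|\equiv2\sum_{j\geq1}k_j^2\pmod4,
\]
and the right side is determined by the length. By Lemma~\ref{lem:sutton}, such a length is not silent in $X/\iota$.

Every other length determines $|u_0|$ and $n$, and it is silent exactly when $p_{24}(n)=0$. Every $n\geq0$ occurs, and $p_{24}(n)$ is the value of Ramanujan's function at $n+1$.
\end{proof}

\end{document}
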